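# Birational maps of Fano double spaces of large index

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\to\mathbb P^n$ be any smooth complex double cover of Fano index $r$, where $2\le r\le n/828$. We prove that $\operatorname{Bir}X=\operatorname{Aut}X$, and that every fibration of $X$ into uniruled varieties is pulled back from $\mathbb P^n$ and has base of dimension less than $2r$. The same method gives complex Fano manifolds of every index $r\ge2$ with no nontrivial birational self-map. It also bounds the bases of uniruled fibrations on very general Fano hypersurfaces.

## 1. Introduction

We work over $\mathbb C$. A *uniruled fibration* on $X$ is a dominant rational map $X\dashrightarrow S$ that contracts a covering family of rational curves. Mori fibre structures and rationally connected fibrations are examples.

### Previous results

The method of maximal singularities determines the birational self-maps and fibrations of many Fano manifolds of index one, including smooth double spaces [P1]. In index two, Pukhlikov did this for *general* double spaces [P2] and *general* hypersurfaces of large dimension [P3]. He conjectured that on a smooth hypersurface of index $r$ and degree at least $\lfloor (n+5)/2\rfloor$, every rationally connected fibration has base of dimension at most $r-1$ [P3, Conjecture 1].

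Much less is known for index $r\ge3$.

* Chen and Stapleton [CS2] constructed Fano varieties of arbitrarily large index with finite birational automorphism group in positive characteristic. They asked whether this can be used to obtain finiteness over $\mathbb C$. Chen, Ji and Stapleton [CJS] proved that $\operatorname{Bir}X$ is torsion-free for very general complex hypersurfaces of degree at least $5\lceil (n+3)/6\rceil$. To my knowledge, finiteness was not known for any complex Fano manifold of index at least three.
* Many very general hypersurfaces and cyclic covers are irrational, have no conic bundle structure, or have no map of small degree to a ruled variety [K1, K2, O, CS1].
* Quantum cohomology has recently given irrationality of every smooth member in various families; see [CHL], and [Q] for the approach to complete intersections. These results concern rationality rather than self-maps or fibrations.

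### New results

**Theorem A.** *Let $\sigma\colon X\to\mathbb P^n$ be the double cover branched along any smooth hypersurface of degree $2(n+1-r)$, so that $X$ has index $r$. Assume $r\ge2$ and $n\ge 828\,r$.*

1. *Every uniruled fibration $X\dashrightarrow S$ factors through $\sigma$, and $\dim S\le 2r-1$. In particular, $X$ is irrational and is not birational to a conic bundle.*
2. *Every birational map from $X$ to a smooth Fano double space of index at least two is an isomorphism.*
3. *The group $\operatorname{Bir}X=\operatorname{Aut}X$ is finite. It is $\mathbb Z/2$ for a general branch divisor.*

**Theorem B.** *For every $r\ge2$ there is a complex Fano manifold of Picard rank one and index $r$ with $\operatorname{Bir}X=\{1\}$.*

**Theorem C.** *There is an absolute constant $c_0$ such that every uniruled fibration $X\dashrightarrow S$ on a very general Fano hypersurface of dimension $n$ and index $r$ satisfies*
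$$\dim S<c_0\,r^{1/3}n^{2/3}.$$
*In particular, the fibres have dimension $n-o(n)$ when $r=o(n)$.*

The constants are not optimised. Linear projections give fibrations with $\dim S=r-1$. I do not prove this expected sharp bound in Theorem A or C.

All three theorems follow from a descent theorem. For a finite cover $\sigma\colon X\to Z$, call a line $\ell\subset Z$ *split* if the scheme $\sigma^{-1}(\ell)$ is not integral. We write $H$ for the hyperplane class and all its pull-backs.

**Theorem D.** *Let $Z\subset\mathbb P^{n+1}$ be a smooth hypersurface of degree $\varepsilon+1$, so that $Z=\mathbb P^n$ if $\varepsilon=0$. Let $\sigma\colon X\to Z$ be finite of degree $p\ge2$, with ramification divisor $R$. Suppose that $X$ is smooth, $\operatorname{Pic}X=\mathbb ZH$ and $-K_X=rH$ with $r\ge1$. Put $\kappa=3p^2+5p+1$, and assume:*

1. *the pair $(X,\frac1{p-1}R)$ is canonical;*
2. *the split lines form a family of dimension at most $5n/3$;*
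3. *$n\ge72\varepsilon+36\kappa r$.*

*Then every uniruled fibration $X\dashrightarrow S$ factors through $\sigma$, and $\dim S<pr+\varepsilon$.*

### The idea

In [P2, §2], Pukhlikov excludes a maximal subvariety that is not a full preimage. He compares the multiplicities of the linear system along it and along its Galois conjugate, and tests them on preimages of lines and conics. We apply this comparison to all valuations at once, so that maximal singularities need not be classified.

Suppose a pencil with uniruled members has unequal multiplicities at conjugate valuations. Multiplier ideals convert the difference into a rational function $\theta$ on $Z$. The Noether–Fano inequality forces the fibres of $\theta$ to contain many lines. An argument with arcs then shows that the worst singularity of $\theta$ is swept out by lines, all of them split. There are too many such lines for a smooth cover.

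## 2. Standard facts

**Valuations.** A divisorial valuation on a smooth variety $Z$ has the form $v=q\operatorname{ord}_E$, where $q$ is a positive integer and $E$ is a prime divisor on a smooth model $Y\to Z$. Its log discrepancy is
$$A(v)=q(1+\operatorname{ord}_EK_{Y/Z}).$$
The restriction of a divisorial valuation to a subfield containing $\mathbb C$ is trivial or divisorial. If $\widetilde X\to Z$ is generically finite, $\widetilde X$ is smooth and $D\subset\widetilde X$ is a prime divisor, then the restriction of $\operatorname{ord}_D$ to $\mathbb C(Z)$ has log discrepancy $1+\operatorname{ord}_DK_{\widetilde X/Z}$.

Let $\varphi(v)$ be a rational linear combination of the orders of finitely many nonzero ideals. If $\varphi$ takes a positive value, then $\varphi/A$ attains its maximum at a divisor on a log resolution of these ideals. This follows from $A(v)\ge\sum v(E_i)A(\operatorname{ord}_{E_i})$, where $\sum E_i$ is the normal crossing divisor of the resolution.

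**Multiplier ideals** [L, Chapter 9]. For $J=\mathcal J(\mathfrak a^c)$, the definition and subadditivity give
$$c\,v(\mathfrak a)-A(v)<v(J)\le c\,v(\mathfrak a).\tag{1}$$
Let $Z$ be as in Theorem D, so that $K_Z=-(n+1-\varepsilon)H$. If $\mathfrak a(k)$ is globally generated, then so is $J(\lfloor ck\rfloor+\varepsilon)$, by Nadel vanishing and Castelnuovo–Mumford regularity. A general section $f$ of this sheaf satisfies
$$v(J)\le v(f)\le v(J)+A(v)\quad\text{for all }v,\tag{2}$$
because on a log resolution of $J$ the moving part of $\operatorname{div}f$ is smooth.

**Arcs** [ELM, §2]. For $v=q\operatorname{ord}_E$, let $C_Z(v)$ be the closure, in the arc space of $Z$, of the images of the arcs on $Y$ that meet $E$ with order $q$ at a general point. This is an irreducible closed cylinder of codimension $A(v)$, and it determines $v$.

Let $U\to Z$ be a dominant morphism of smooth projective varieties, and let $w$ be a divisorial valuation on $U$ with nontrivial restriction $v$. Then
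$$\text{the image of }C_U(w)\text{ is a dense subset of }C_Z(v).\tag{3}$$
Indeed, on suitable models the divisor of $w$ dominates that of $v$. At a general point the map has the analytic form $x_1=u_1^b$ and $x_i=u_i$ for $2\le i\le\dim Z$, and (3) follows.

**Rational curves.** Let $V$ be smooth and projective.

* If $(V,\Delta)$ is klt and $K_V+\Delta$ is not pseudo-effective, some $(K_V+\Delta)$-MMP ends with a Mori fibre space [BCHM, Corollary 1.3.3].
* A divisor is not pseudo-effective if and only if it is negative on some covering family of curves [BDPP].
* (Miyaoka–Mori.) If $H$ is nef and $K_V\cdot C<0$, then through every point of $C$ passes a rational curve of $H$-degree at most $2\dim V\,\dfrac{H\cdot C}{-K_V\cdot C}$ [K2, II.5.8].

Finally, if $V\to\mathbb P^N$ is generically finite onto its image, then
$$K_V+(\dim V+1)H\ \text{ is effective.}\tag{4}$$
It is the ramification class of a general linear projection to $\mathbb P^{\dim V}$.

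## 3. Producing lines

**Lemma 1.** *Let $V$ be smooth and projective of dimension at least two. Let $H$ be big and base-point-free, let $a\ge1$ be an integer, and let $D$ be a general member of a base-point-free linear system. If $K_V+D+aH$ is not pseudo-effective, then $K_S+aH|_S$ is not pseudo-effective for any component $S$ of $D$.*

*Proof.* Choose a klt boundary $\Delta\sim_{\mathbb Q}D+aH$. An MMP gives a birational contraction $V\dashrightarrow V'$, with $V'$ $\mathbb Q$-factorial, and a Mori fibre space $V'\to B$. Denote push-forwards by primes. Then $K_{V'}+D'+aH'$ is negative on curves in the fibres. Since $D$ is general, $S$ is not contracted. Let $T$ be the normalisation of $S'$.

The general fibre of $T$ over its image in $B$ has positive dimension. Otherwise $V'\to B$ would have general fibre $\Gamma\cong\mathbb P^1$ with $S'\cdot\Gamma\ge1$. Since $H'$ is big, this would give $(K_{V'}+D'+aH')\cdot\Gamma\ge-2+1+a\ge0$.

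Let $U\subset T$ be a smooth open set, with complement of codimension at least two, on which the birational map $\rho\colon T\dashrightarrow S$ is a morphism. The four classes
$$K_U-\rho^*K_S,\qquad (K_{V'}+S')|_U-K_U,\qquad (D'-S')|_U,\qquad H'|_U-\rho^*H$$
are effective. The second is the different, and the fourth is the fixed part of the restriction of the transformed system $|H|$.

General complete intersection curves in general fibres of $T\to B$ lie in $U$ and form a covering family. Their images in $S$ are therefore negative on $K_S+aH$. ∎

**Lemma 2.** *Let $V$ be smooth and projective of dimension $f$, mapping birationally onto $\overline V\subset\mathbb P^N$. Let $a,\nu$ be integers such that $K_V+aH$ is not pseudo-effective and*
$$0\le\nu\le6a-4f-N-3.$$
*Then the lines in $\overline V$ through a general point form a family of dimension at least $\nu$.*

*Proof.* By (4), $a\le f$. Put $j=3a-2f-1$. Then $\nu\le2j-N-1$, and
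$$a-j=2(f-a)+1\ge1,\qquad f-j=3(f-a)+1\ge1.$$
Let $V_j$ be a component of the preimage of a general linear subspace $\Lambda$ of codimension $j$. By Lemma 1, applied $j$ times, $K_{V_j}+(a-j)H$ is not pseudo-effective. By [BDPP] and Miyaoka–Mori, $V_j$ is covered by rational curves of degree at most $2(f-j)/(a-j)<3$.

Fix a general point $x\in\overline V$. For general $\Lambda\ni x$, the intersection $\overline V\cap\Lambda$ thus contains a line or a smooth conic through $x$. Containing a given line through $x$ imposes $j$ conditions on $\Lambda$, and containing a given smooth conic imposes $2j$. So either the lines through $x$ form a family of dimension at least $j\ge\nu$, and we are done, or the smooth conics through $x$ contain an irreducible family of dimension at least $2j$.

In the second case, let $Q$ be the closure of that family in the Hilbert scheme of conics. Since $2j>N\ge f$, a positive-dimensional subfamily passes through $x$ and a second fixed point. By bend-and-break, $Q$ contains a singular conic. The singular conics form a Cartier divisor, so those in $Q$ form a family of dimension at least $2j-1$.

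Each of them contains a line of $\overline V$ through $x$. The conics in $\mathbb P^N$ containing a given line form a family of dimension $N$. Hence the lines through $x$ form a family of dimension at least $2j-1-N\ge\nu$. ∎

## 4. Extremal valuations are swept out by lines

**Proposition 3.** *Let $\sigma\colon X\to Z$ be a finite surjective morphism of smooth projective $n$-folds, with $Z\subset\mathbb P^N$, and let $\theta\in\mathbb C(Z)$ be nonconstant. Let $\mathcal L$ be an irreducible closed family of lines covering $Z$, such that $\dim\mathcal L\ge n-1+\nu$ with $\nu\ge0$, and $\theta$ is constant on its general member.*

*Suppose that $v=\operatorname{ord}_E$ maximises $v(\theta)/A(v)$ and has more than one extension to $\mathbb C(X)$. Then the split lines form a family of dimension at least $2\nu$.*

*Proof.* Note that $v(\theta)>0$. Let $B\subset Z$ be the centre of $v$, and let $Y\to Z$ be a smooth projective model containing $E$.

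*Step 1: limit lines.* Let $\Gamma$ be the normalisation of the closure in $\mathcal L\times Y$ of the universal line over the open set where $Y\to Z$ is an isomorphism. The map $\Gamma\to Y$ is surjective. Choose a prime component $G$ of the preimage of $E$ that dominates $E$, and put $w=\operatorname{ord}_G$. Then $w|_{\mathbb C(Z)}=qv$ for some $q\ge1$.

Let $\mathcal L_0$ be the image of $G$ in $\mathcal L$. A general fibre of $G\to E$ has dimension at least $\nu$ and maps finitely to $\mathcal L$. So the lines of $\mathcal L_0$ through a general point of $B$ form a family of dimension at least $\nu$.

*Step 2: these lines lie in $B$.* The pull-back of $\theta$ to $\Gamma$ belongs to $\mathbb C(\mathcal L)$, and $w(\theta)>0$. Hence $w|_{\mathbb C(\mathcal L)}=b\operatorname{ord}_D$, where $b\ge1$ and $D$ is a smooth prime divisor on a smooth projective model $\mathcal L'\to\mathcal L$. The image of $D$ is $\mathcal L_0$.

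Let $\pi\colon U\to\mathcal L'$ be the universal line. Put
$$w'=b\operatorname{ord}_{\pi^{-1}(D)},\qquad v'=w'|_{\mathbb C(Z)}.$$
Since $w$ and $w'$ agree on $\mathbb C(\mathcal L)$, we have $v'(\theta)=qv(\theta)>0$.

The set $C_U(w')$ consists of all arcs of order at least $b$ along the smooth divisor $\pi^{-1}(D)$. Thus it contains $C_U(w)$. By (3),
$$C_Z(qv)\subset C_Z(v'),\qquad\text{and so}\qquad A(v')\le A(qv).$$
Maximality of $v(\theta)/A(v)$ forces equality. The two irreducible cylinders therefore coincide, and $v'=qv$.

The centre of $v'$ is the union of the lines of $\mathcal L_0$. So this union is $B$. By Step 1, $\dim B\ge\nu+1$. Counting pointed lines gives $\dim\mathcal L_0+1\ge\dim B+\nu$. Hence $\dim\mathcal L_0\ge2\nu$.

*Step 3: these lines are split.* Let $\mathcal O$ be the completed local ring of $U$ at the generic point of $\pi^{-1}(D)$, with fraction field $K$. Write $X\times_Z\operatorname{Spec}\mathcal O=\operatorname{Spec}\mathcal A$. As $\sigma$ is flat, $\mathcal A$ is finite and free over $\mathcal O$.

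Suppose that the general line of $\mathcal L_0$ is not split. Then the closed fibre of $\mathcal A$ is the function field of an integral curve over $\mathbb C(D)$. Hence $\mathcal A$ is a discrete valuation ring, and $\mathbb C(X)\otimes_{\mathbb C(Z)}K$ is a field.

But by Step 2, $K$ contains the $v$-adic completion of $\mathbb C(Z)$. The tensor product of $\mathbb C(X)$ with that completion has one factor for each extension of $v$, hence at least two factors. This is a contradiction. ∎

## 5. Proof of Theorem D

Put
$$a=n+1-2\varepsilon-\kappa r,\qquad \nu=n+6-12\varepsilon-6\kappa r.$$
Hypothesis 3 gives $a\ge1$ and $\nu>5n/6$. Moreover, $\nu\le6a-4f-(n+1)-3$ for all $f\le n-1$. Lemma 2 therefore has the following consequence.

> **(∗)** Let $\psi\colon Y\to T$ be a nonconstant morphism from a smooth projective model $Y\to Z$. Suppose that $K_V+aH$ is not pseudo-effective for the components $V$ of a general fibre. Then $Z$ is covered by an irreducible family of lines, of dimension at least $n-1+\nu$, whose general member is contracted by $\psi$.

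### Step 1. The Noether–Fano inequality

Let $Y\to Z$ be any smooth projective model, and let $\widetilde X\to X$ be a smooth projective model mapping to $Y$. Let $C$ be a free rational curve on $\widetilde X$, and put $\delta=H\cdot C>0$. Divisors on $Y$ are intersected with $C$ after pull-back.

Let $D$ run over the prime divisors of $\widetilde X$ that are exceptional over $X$. Put
$$a_D=\operatorname{ord}_DK_{\widetilde X/X}\ge1,\qquad v_D=\operatorname{ord}_D|_{\mathbb C(Z)},\qquad \mu_D=D\cdot C\ge0.$$
Since $K_{\widetilde X}\cdot C<0$, we have $\sum\mu_Da_D<r\delta$. By hypothesis 1,
$$\operatorname{ord}_DK_{\widetilde X/Z}=a_D+\operatorname{ord}_DR\le p\,a_D.$$
Thus $A(v_D)\le(p+1)a_D$, and
$$\sum\mu_DA(v_D)<(p+1)r\delta.\tag{5}$$
The pull-back of $K_{Y/Z}$ is at most $K_{\widetilde X/Z}$. It is supported on the divisors $D$, because $\sigma$ is finite. Hence $K_{Y/Z}\cdot C<pr\delta$, that is,
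$$\bigl(K_Y+(n+1-\varepsilon-pr)H\bigr)\cdot C<0.\tag{6}$$

### Step 2. Comparing conjugate multiplicities

Let $h\in\mathbb C(X)$ be nonconstant, and constant on a covering family of rational curves. We will show that $h\in\mathbb C(Z)$.

Write $h=g_0/g_1$ with $g_i\in H^0(X,kH)$ having no common divisor, and put $\mathfrak b=(g_0,g_1)$. In Step 1, we can always take $\widetilde X$ so that $h$ is a morphism, and take $C$ in a fibre of $h$. Then
$$\sum\mu_D\operatorname{ord}_D(\mathfrak b)=k\delta.\tag{7}$$

Let $v$ be a divisorial valuation of $\mathbb C(Z)$. Extend it to a Galois closure of $\mathbb C(X)$, and pull it back along the $p$ embeddings of $\mathbb C(X)$. This lists all extensions $v_1,\dots,v_p$ of $v$ to $\mathbb C(X)$, possibly with repetitions. Define
$$\alpha(v)=\frac1p\sum_iv_i(\mathfrak b),\qquad \beta(v)=\min_iv_i(\mathfrak b),\qquad u(v)=\alpha(v)-\beta(v)\ge0.$$
If $u(v)>0$, then $v$ has more than one extension. Also
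$$v_i(\mathfrak b)-\beta(v)\le p\,u(v)\quad\text{for each }i.\tag{8}$$

Both $\alpha$ and $\beta$ come from ideals on $Z$. For $g\in\langle g_0,g_1\rangle$, let $e_j(g)\in H^0(Z,jkH)$ be the $j$-th elementary symmetric function of its conjugates. As $g$ varies, let $\mathfrak a_1$ be generated by the sections $e_p(g)^{(p-1)!}$, and $\mathfrak a_2$ by the sections $e_j(g)^{p!/j}$ with $1\le j\le p$. All these sections have degree $p!\,k$.

The Newton polygon gives $\min_jv(e_j(g))/j=\min_iv_i(g)$. For a given $v$, a general $g$ computes all the $v_i(\mathfrak b)$ simultaneously. Therefore
$$v(\mathfrak a_1)=p!\,\alpha(v),\qquad v(\mathfrak a_2)=p!\,\beta(v).$$

### Step 3. The function $u$ vanishes identically

Suppose not. By §2, there are a rational number $\lambda>0$ and a valuation $v_0$ such that
$$\lambda u(v)\le A(v)\ \text{ for all }v,\qquad \lambda u(v_0)=A(v_0).\tag{9}$$
Put
$$J_i=\mathcal J\bigl(\mathfrak a_i^{3\lambda/p!}\bigr),\qquad q=\lfloor3\lambda k\rfloor+\varepsilon.$$
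Both sheaves $J_i(q)$ are globally generated. Take general sections $f_1,f_2$ of them, and set $\theta=f_1/f_2$. By (1) and (2),
$$v(\theta)<3\lambda u(v)+2A(v)\quad\text{for all }v.\tag{10}$$
By generality, $v_0(f_2)=v_0(J_2)$. So (1) and (9) give
$$v_0(\theta)>3\lambda u(v_0)-A(v_0)=2A(v_0).$$
Thus $\theta$ is nonconstant, and the maximum of $v(\theta)/A(v)$ exceeds $2$. By (10), any valuation attaining this maximum has $u(v)>0$. It therefore has more than one extension to $\mathbb C(X)$.

We now show that the fibres of $\theta$ contain many lines. Choose $Y$ so that $\theta\colon Y\to\mathbb P^1$ is a morphism, with fibre class $\Theta$. Then choose $\widetilde X$ and $C$ as in Steps 1 and 2.

The class $\Theta$ is $qH$ minus the common part of $\operatorname{div}f_1$ and $\operatorname{div}f_2$. By (1), both $v(f_i)$ are at least $3\lambda\beta(v)-A(v)$. Using (7), then (8) and (9), and then (5), we get
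$$\begin{aligned}
\Theta\cdot C&\le q\delta-\sum\mu_D\bigl(3\lambda\beta(v_D)-A(v_D)\bigr)\\
&\le\varepsilon\delta+3\lambda\sum\mu_D\bigl(\operatorname{ord}_D(\mathfrak b)-\beta(v_D)\bigr)+\sum\mu_DA(v_D)\\
&\le\varepsilon\delta+(3p+1)\sum\mu_DA(v_D)\\
&<\bigl(\varepsilon+(3p+1)(p+1)r\bigr)\delta .
\end{aligned}$$
This bound is independent of $k$ and $\lambda$. Since $\kappa=p+(3p+1)(p+1)$, adding (6) gives
$$(K_Y+\Theta+aH)\cdot C<0.$$

So $K_Y+\Theta+aH$ is not pseudo-effective. By Lemma 1, statement (∗) applies to $\theta$. Proposition 3 now gives a family of split lines of dimension at least $2\nu>5n/3$. This contradicts hypothesis 2. Hence $u\equiv0$.

### Step 4. The function $h$ descends

Consider the linear subsystem of $|pkH|$ on $Z$ spanned by the norms $e_p(g)$. Let $\psi\colon Y\to T$ resolve the map it defines. Up to sign, the characteristic polynomial of $h$ is $e_p(g_0-tg_1)/e_p(g_1)$. So its coefficients are rational functions on $T$. In particular, $\psi$ is nonconstant.

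Choose $\widetilde X$ and $C$ for this $Y$. Since $u\equiv0$, the base ideal of the system has order $p\alpha(v_D)=p\operatorname{ord}_D(\mathfrak b)$ along $D$. By (7), $\psi$ contracts the image of $C$.

These images cover the general fibres of $\psi$, and $K_V=K_Y|_V$ on a component $V$ of such a fibre. By (6), and since $a\le n+1-\varepsilon-pr$, statement (∗) applies. We obtain a covering family of lines contracted by $\psi$, of dimension at least $n-1+\nu>5n/3$.

Its general member $\ell$ is not split. On the integral curve $\sigma^{-1}(\ell)$, the function $h$ is a root of a monic polynomial with constant coefficients, so it is constant. Thus $h$ is constant on general fibres of $\sigma$, and $h\in\mathbb C(Z)$.

### Step 5. The dimension of the base

Let $X\dashrightarrow S$ be a uniruled fibration. By Step 4, $\mathbb C(S)\subset\mathbb C(Z)$. Choose $Y$ resolving $Z\dashrightarrow S$, and take $C$ in a fibre.

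By (6), $K_V+(n+1-\varepsilon-pr)H$ is not pseudo-effective on a component $V$ of a general fibre of $Y\to S$. By (4),
$$n+1-\varepsilon-pr\le\dim V=n-\dim S.$$
This proves Theorem D. ∎

## 6. Smooth cyclic covers have few split lines

For $p$ prime, a line $\ell$ is split in the cover $y^p=F$ exactly when $F|_\ell$ is a $p$-th power, possibly zero. The proof below uses restriction to a diagonal, an idea going back to Birch [B].

**Lemma 4.** *Let $\{F=0\}\subset\mathbb P^N$ be smooth of degree $pm$, with $(p-1)m\ge N/3$. The lines on which $F$ is a $p$-th power form a family of dimension at most $5N/3-2$.*

*Proof.* Take an irreducible component of this family, of codimension $c$ in the Grassmannian. We must show $c\ge N/3$, so we may assume $c<(p-1)m$. The pairs $(x,z)$ spanning a line of this component form a locally closed subvariety $\Sigma\subset\mathbb C^{2N+2}$ of codimension $c$. Put
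$$\Phi(x,z)=F(x+tz)\in\mathbb C[t].$$

At a general point of $\Sigma$, write $\Phi=g^p$. Either $g$ vanishes identically on $\Sigma$, or it has degree $m$ and can be chosen locally holomorphically on $\Sigma$. In both cases the derivatives of $\Phi$ along $\Sigma$ are multiples of $g^{p-1}$. Choose a monic polynomial $\varphi$ of degree $c+1$ dividing $g^{p-1}$.

The linear map $d\Phi\colon\mathbb C^{2N+2}\to\mathbb C[t]/(\varphi)$ kills the tangent space of $\Sigma$, so it has rank at most $c$. Hence some nonzero functional $\xi$ on $\mathbb C[t]/(\varphi)$ satisfies
$$\xi\bigl(\partial_iF(x+tz)\bigr)=0\qquad(0\le i\le N).\tag{11}$$
The pairs $(\varphi,[\xi])$ form a variety of dimension $2c+1$.

For a fixed pair, (11) defines a closed cone in $\mathbb C^{2N+2}$. The polynomials $(1+bt)^{pm-1}$, for $b\in\mathbb C$, span $\mathbb C[t]/(\varphi)$. Choose $b$ with $\xi((1+bt)^{pm-1})\ne0$. On the subspace $z=bx$, equations (11) say that all $\partial_iF(x)$ vanish, so $x=0$. The cone therefore has dimension at most $N+1$.

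It follows that $2N+2-c\le(N+1)+(2c+1)$, which is $c\ge N/3$. ∎

## 7. Proofs of Theorems A, B and C

All the covers below have Picard group $\mathbb ZH$, by the Lefschetz theorem for weighted complete intersections [M]. In each case $R$ is a smooth divisor taken with multiplicity at most $p-1$, so hypothesis 1 of Theorem D holds.

### Proof of Theorem A

Here $p=2$, $\varepsilon=0$ and $36\kappa=828$. Lemma 4 gives hypothesis 2. So Theorem D proves part 1.

For part 2, let $\chi\colon X\dashrightarrow X'$ be birational, where $\sigma'\colon X'\to\mathbb P^n$ has index at least two. A general pencil of hyperplanes gives a fibration of $X'$ into Fano manifolds, which are uniruled. The functions defining such pencils generate $\mathbb C(\mathbb P^n)$. By part 1,
$$\chi^*\sigma'^*\mathbb C(\mathbb P^n)\subset\sigma^*\mathbb C(\mathbb P^n).$$
The field $\mathbb C(X)$ has the same degree over both subfields, so they are equal.

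The ramification divisor $R$ is smooth and irreducible, and $K_X+R$ is ample. So $R$ is of general type. Exceptional divisors over a smooth variety are ruled, hence $\chi$ does not contract $R$. Its image is ramified over the common subfield, so it is the ramification divisor $R'$ of $\sigma'$.

The pairs $(X,R)$ and $(X',R')$ are canonical. Passing to a common resolution shows that $\chi$ identifies the section rings of $K_X+R$ and $K_{X'}+R'$. The latter divisor is therefore big, hence ample, as $X'$ has Picard rank one. Taking Proj shows that $\chi$ is an isomorphism.

For part 3, an automorphism of $X$ preserves $H$. It induces a linear automorphism of the branch hypersurface, which determines it up to the covering involution. The group of these linear automorphisms is finite, and it is trivial for a general hypersurface [MM]. ∎

### Proof of Theorem B

Choose $n\ge1548\,r$ with $n+1-r=2m$ even. Let $X\to\mathbb P^n$ be the triple cover
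$$y^3+F_2(x)\,y+F_3(x)=0,$$
where $y$ has weight $m$ and $F_i$ is a general form of degree $im$. Then $X$ is smooth and $-K_X=rH$. The ramification divisor $R\sim2mH$ is given by $F_2=-3y^2$ and $F_3=2y^3$. It is smooth by Bertini's theorem, and irreducible since it is ample.

Splitness is a closed condition on $(F_2,F_3,\ell)$. So the dimension of the family of split lines is upper semicontinuous in $(F_2,F_3)$. By Lemma 4 it is at most $5n/3$ when $F_2=0$ and $\{F_3=0\}$ is smooth. Hence the same holds for our $X$.

Since $36\kappa=1548$ for $p=3$, Theorem D applies. The proof of Theorem A(2), with $X'=X$, gives $\operatorname{Bir}X=\operatorname{Aut}X$.

An automorphism lifts to the section ring of $H$. It acts linearly on $x$ and sends $y$ to $cy+g(x)$. The equation has no $y^2$ term, so $g=0$. The linear part then preserves $\{F_3=0\}$, so it is scalar by [MM]. After rescaling, it is the identity. Comparing coefficients gives $c^3=c^2=1$, so $c=1$. ∎

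### Proof of Theorem C

We show that $c_0=2100$ works. Put $\tau=(n/r)^{1/3}$, so the claim is $\dim S<2100\,n/\tau$. This is trivial if $\tau\le2100$. Otherwise, choose a prime $p$ with $\tau/14\le p\le\tau/7$. Then $p\ge150$.

Write the degree of $X$ as $d=n+2-r=pm+b$ with $0\le b<p$. Choose forms $G,F$ over $\mathbb Q$, of degrees $m$ and $pm$, defining smooth transversal hypersurfaces in $\mathbb P^{n+1}$. Consider the cyclic cover
$$X_0=\{G=0,\ y^p=F\}\longrightarrow Z=\{G=0\}.$$
It has index $r'=r+b\le pr$, and $\varepsilon=m-1\le n/p$. Moreover,
$$72\varepsilon+36\kappa r'\le\frac n2+110\,p^3r\le n.$$
Lemma 4, with $N=n+1$, gives hypothesis 2. By Theorem D, every uniruled fibration on $X_0$ has base of dimension less than
$$pr'+\varepsilon\le p^2r+n/p<15\,n/\tau.\tag{12}$$

We transfer this bound to $X$ using Mori's degeneration [M], as in [K1]. As $X$ is very general, we may assume that its equation $P$ has coefficients algebraically independent over $\mathbb Q$. In $\mathbb P(1^{n+2},m)\times\mathbb A^1_t$, consider the family
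$$G=ty,\qquad x_0^{\,b}(y^p-F)+tP=0.$$
Its special fibre has $X_0$ as a component, and the family is smooth over $\mathbb A^1$ at the general point of $X_0$. Its generic fibre is the hypersurface
$$x_0^{\,b}(G^p-t^pF)+t^{p+1}P=0,$$
whose coefficients are again algebraically independent over $\mathbb Q$. So a field isomorphism $\mathbb C\cong\overline{\mathbb C(t)}$ identifies $X$ with the geometric generic fibre.

Suppose that $X$ has a uniruled fibration with $s$-dimensional base. After base change to a smooth pointed curve $(T,0)$, it is defined on the generic fibre. Let $\mathcal X\to T$ be the closure of that fibre. The fibration gives a subfield of $\mathbb C(\mathcal X)$ of transcendence degree $s+1$ containing $\mathbb C(T)$.

The restriction of $\operatorname{ord}_{X_0}$ to this subfield is nontrivial, hence divisorial. So the subfield contains functions $h_1,\dots,h_s$ whose restrictions to $X_0$ are defined and algebraically independent.

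Let $\mathcal Y\subset\mathcal X\times\mathbb P^s$ be the closure of their graph. A dense set of points of $\mathcal Y$ lies on rational curves of bounded degree contracted by $\mathcal Y\to T\times\mathbb P^s$. Limits of rational curves have rational components, so every point of $\mathcal Y$ lies on such a curve. A general point of the strict transform of $X_0$ lies on no other component of the special fibre, so the curve through it stays in that strict transform.

Thus $(h_1,\dots,h_s)$ defines a uniruled fibration on $X_0$. By (12), $s<15\,n/\tau$. ∎
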